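\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\p{\partial}\def\e{\epsilon}\def\vt{\vartheta}
\def\bg{\bar g}\def\G{\mathbf G}\def\Q{\mathsf Q}\def\y{\langle y\rangle}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cT{\mathcal T}\def\cW{\mathcal W}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\newcommand{\be}{\begin{equation}}\newcommand{\ee}{\end{equation}}
\allowdisplaybreaks

\begin{document}

\title[Bartnik mass of rotating bodies and black holes]{The Bartnik quasi-local mass of rotating bodies and Kerr black holes}
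\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bartnik mass of a region is the least ADM mass of its admissible extensions, and Bartnik conjectured that it is attained by a stationary vacuum extension. We prove this for all sufficiently large coordinate spheres in every asymptotically flat stationary vacuum spacetime of positive mass, and for weakly gravitating stationary bodies. In particular, the spacetime Bartnik mass of a large sphere in Kerr is exactly the Kerr mass, and every minimizer is a slice of Kerr. The competing extensions satisfy the dominant energy condition, but are not assumed to be symmetric, maximal, or close to the stationary one.
\end{abstract}

\maketitle

\section{Introduction}

Many inequalities for quasi-local mass are proved by attaching an asymptotically flat extension to a region and applying a global theorem. Shi and Tam \cite{ST} obtained the positivity of the Brown--York mass in this way. Chen and McCormick \cite{CM} used extensions modelled on Reissner--Nordstr\"om to obtain sharp charged quasi-local Penrose inequalities. Behind such arguments is the question of which extension is best. Bartnik \cite{B89,B02} defined the mass of a region to be the least mass of its extensions, and conjectured that the best extension exists and is stationary vacuum.

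Much is known about the properties a minimizer must have \cite{Co,AJ,An,HL}, and minimizers do not always exist \cite{AJ}. In time symmetry, An and Huang have constructed static extensions and studied the stability of the mass at them \cite{AH,AH26}. Positivity of spacetime Bartnik masses is studied in \cite{AKMS}. To show that a given extension has less mass than \emph{all} others, the available method has been to use a global inequality for which it is the case of equality. The positive mass theorem does this for Minkowski space, and the Penrose inequality does it for Schwarzschild; see \cite{HI,Br} in time symmetry and the recent preprint \cite{O1} in general. Inequalities that single out Kerr, such as \cite{O2}, require axisymmetry, and without symmetry the angular momentum gives no lower bound on the mass \cite{HSW}. To our knowledge, no rotating exterior has been shown to be a minimizer.

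Here we show that \emph{every} stationary vacuum end of positive mass is a minimizer, starting from a large enough sphere. We write $(E,\mathbf P)$ for the ADM energy-momentum.

\begin{definition}
Let $\Omega$ be a region in an initial data set, with outer boundary a sphere $\Sigma$. An extension of $\Omega$ is an asymptotically flat initial data set $(M,g,k)$ that satisfies the dominant energy condition, is diffeomorphic to $\R^3$ minus an open ball, and joins $\Omega$ smoothly along $\Sigma$. For $0<\alpha\le1$, it is $\alpha$-admissible if every surface in $M$ enclosing $\Sigma$ has area at least $\alpha|\Sigma|$. The Bartnik mass $\mathfrak m_B(\Omega)$ is the infimum of $\sqrt{E^2-|\mathbf P|^2}$ over $1$-admissible extensions.
\end{definition}

The case $\alpha=1$ is Bray's outer-minimizing condition \cite{Br}. Some such condition is needed to stop $\Omega$ being hidden behind a small neck. We write stationary metrics as
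\be\label{stat}
\mathbf g_0=-V_0^2(dt+\vt_0)^2+\gamma_0,
\ee
and denote the data induced on $\{t=0\}$ by $(g_0,k_0)$.

\begin{thm}\label{A}
Let $\mathbf g_0$ be a smooth stationary vacuum metric, defined for large $|x|$, such that for some $m>0$
\be\label{asym}
\gamma_0-\Big(1+\frac{2m}{|x|}\Big)g_{\R^3},\quad V_0-1+\frac m{|x|},\quad \vt_0\quad\text{are }O_5(|x|^{-2}).
\ee
For each $\alpha\in(0,1]$ there is $r_0$ such that, for $r\ge r_0$, every $\alpha$-admissible extension $(M,g,k)$ of $\Omega_r=\{t=0,\ |x|\le r\}$ satisfies
\[
E\ge\sqrt{m^2+|\mathbf P|^2}.
\]
If equality holds, then $(M,g,k)$ is the data induced by $\mathbf g_0$ on a spacelike graph over $\{|x|\ge r\}$. In particular $\mathfrak m_B(\Omega_r)=m$, and the stationary exterior attains the infimum.
\end{thm}

Asymptotically flat stationary vacuum ends of positive mass admit coordinates satisfying \eqref{asym} \cite{BS}. This includes Kerr with any angular momentum. We deduce Theorem \ref{A} from a statement about material bodies. Let $B=B_1$ be the unit ball, and fix a non-negative function $\rho\in C_c^\infty(B_{1/3})$, $\rho\not\equiv0$.

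\begin{definition}\label{body}
Let $0<\e\le\eta$. A smooth metric \eqref{stat} on $\R\times\R^3$, with Einstein tensor $\G_0$, is an $(\e,\eta)$-body if it is vacuum outside $B_{1/3}$, the data $(g_0,k_0)$ satisfies the dominant energy condition, and
\[
\|(\gamma_0-g_{\R^3},V_0-1,\vt_0)\|_{C^5_{-3/4}}\le\e,\qquad \|\G_0-\e\rho\,dt^2\|_{C^2}\le\eta\e.
\]
\end{definition}

Thus the field is weak, and the stresses and currents are small compared with the density. Let $m_0$ be the ADM energy of $g_0$.

\begin{thm}\label{B}
There is $\eta_0=\eta_0(\rho,\alpha)>0$ such that, for any $(\e,\eta)$-body with $\eta\le\eta_0$, every $\alpha$-admissible extension of $(\overline B,g_0,k_0)$ satisfies
\[
E\ge\sqrt{m_0^2+|\mathbf P|^2}.
\]
If equality holds, then the extension is the data induced by $\mathbf g_0$ on a spacelike graph over $\R^3\setminus B$.
\end{thm}

\begin{remark}
The constants $r_0$ and $\eta_0$ are independent of the extension, which may contain strong fields and trapped surfaces. We do not treat spheres close to a horizon, Maxwell fields, or the variant of $\mathfrak m_B$ in which one only forbids marginally trapped surfaces.
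\end{remark}

The proof starts from the Jang deformation $\bg=g+V^2\vt^2$ of Schoen and Yau \cite{SY}, with a warping factor as in Bray and Khuri \cite{BK} and a twist as in Cha and Khuri \cite{CK}. To $\bg$ we apply the level set inequality of \cite{BKKS,HKK}. Like Dong and Song \cite{DS}, we use the resulting functions as coordinates where they are almost orthonormal. There we expand the inequality about $\mathbf g_0$ and show that the Hessian term absorbs all errors. For this to work, $V$ and $d\vt$ must be close to $V_0$ and $d\vt_0$ in coordinates that themselves depend on $V$ and $\vt$. We do not solve this coupled system. A finite-dimensional fixed point argument gives an approximate solution whose error is a small multiple of the Hessian term, and this suffices for the sharp result.

Section \ref{S2} collects the results we use. Section \ref{S3} treats the Jang equation, Section \ref{S4} the expansion, and Section \ref{S5} the fixed point. The theorems are proved in Section \ref{S6}.

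\section{Setup and definitions}\label{S2}

For initial data $(g,k)$ put $2\mu=R(g)-|k|_g^2+(\tr_gk)^2$ and $J=\dv_g(k-(\tr_gk)g)$. The dominant energy condition is $\mu\ge|J|_g$. All data is smooth. It is asymptotically flat if, for some $\kappa\in(\frac12,1)$ and $\kappa'>0$,
\[
g-g_{\R^3}=O_3(r^{-\kappa}),\qquad k=O_2(r^{-1-\kappa}),\qquad \mu,J=O_1(r^{-3-\kappa'}).
\]

The following is the inequality of Hirsch, Kazaras and Khuri \cite{HKK} for the data $(\R^3,\bg,\frac13H\bg)$. No energy condition is needed.

\begin{thm}[\cite{HKK}]\label{HKK}
Let $\bg=g_{\R^3}+O_2(r^{-\kappa})$ be a metric on $\R^3$ with integrable scalar curvature, and let $H$ be a smooth function with $|H|+|dH|=O(r^{-2-2\kappa})$. There are $C^2$ solutions $u^i=x^i+O_2(r^{1-\kappa})$ of $\Delta u^i+H|\nabla u^i|=0$, and
\[
16\pi E(\bg)\ge\int\frac{|\nabla^2u^i|^2}{|\nabla u^i|}+\Big(R(\bg)+\frac13H^2-\frac43|dH|\Big)|\nabla u^i|.
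\]
\end{thm}

For a coordinate function there is an exact identity.

\begin{lemma}\label{exact}
Let $\gamma=g_{\R^3}+O_2(r^{-\kappa})$ be a metric on $\R^3$ with integrable scalar curvature. If $u=e\cdot x$ for a Euclidean unit vector $e$, then
\[
16\pi E(\gamma)=\int\frac{|\nabla^2u|^2-(\Delta u)^2}{|\nabla u|}+R(\gamma)|\nabla u|.
\]
\end{lemma}

\begin{proof}
By the Bochner and Gauss formulas, the integrand equals
\[
2\dv\Big(\nabla|\nabla u|-\Delta u\frac{\nabla u}{|\nabla u|}\Big)+2K|\nabla u|,
\]
where $K$ is the Gauss curvature of the level planes. Express $K$ through the connection form of a Gram--Schmidt frame on these planes. The integrand times $\sqrt{\det\gamma}$ then becomes $\p_cZ^c(\gamma,\p\gamma)$, with $Z$ linear in $\p\gamma$. Linearizing at $g_{\R^3}$ gives $\p_cZ^c(g_{\R^3},\p h)=\p_c(\p_bh_{bc}-\p_ch_{bb})$ for every $h$. So $Z(g_{\R^3},\p\gamma)$ has the same flux through each sphere as the ADM integrand. It differs from $Z(\gamma,\p\gamma)$ by $O(r^{-1-2\kappa})$.
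\end{proof}

We next recall the standard reduction of a stationary metric $-V^2(dt+\vt)^2+\bg$ (see \cite{Ge}). Let $\G$ be its Einstein tensor, $e_0=\p_t/V$, and $T=V^3*_{\bg}d\vt$. Then
\be\label{KK}
2\G(e_0,e_0)=R(\bg)+\tfrac32V^2|d\vt|^2,\qquad 2V^2*_{\bg}\G(e_0,\cdot)=-dT,
\ee
where $\G(e_0,\cdot)$ is restricted to $e_0^\perp$ and $|d\vt|$ is the $\bg$-norm as a form. The restriction of $-V\G$ to $e_0^\perp$ is the gradient, with respect to $\bg$, of
\be\label{action}
\int V\big(R(\bg)+\tfrac12V^2|d\vt|^2\big)\,dv_{\bg}.
\ee

The last lemma of this section reduces mass to energy and makes the energy condition strict.

\begin{lemma}\label{reduce}
Let $(N,g,k)$, with $N\cong\R^3$, be asymptotically flat and satisfy the dominant energy condition, strictly somewhere. Suppose all bounded sets containing a given ball have perimeter at least $A$. Let $E_*=(E+\mathbf v\cdot\mathbf P)/\sqrt{1-|\mathbf v|^2}$, where $|\mathbf v|<1$. Then $(g,k)$ is a limit in $W^{2,4}_{loc}\times W^{1,4}_{loc}$ of asymptotically flat data on $N$ whose energies tend to $E_*$, which obey the perimeter bound with $A/2$, and which satisfy
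\be\label{strict}
\mu>|J|_g,\qquad |k|_g^2/(\mu-|J|_g)\to0\ \text{ at infinity}.
\ee
\end{lemma}

\begin{proof}
Extend the asymptotic chart to a global chart with radial function $r$. By the density theorem of \cite[Section 6]{EHLS} (see also \cite{LLU}), we can approximate the data, in weighted $W^{2,4}\times W^{1,4}$ and in $(E,\mathbf P)$, by data that satisfies the dominant energy condition and is vacuum with harmonic asymptotics near infinity. The development of such an end contains the far part of every boosted slice \cite{CO}, and $(E,\mathbf P)$ transforms as a Lorentz vector \cite{Ch}.

Bend the slice into the boosted one of energy approximately $E_*$, using a logarithmic cutoff on $r_1<r<r_1^2$. The new metric is unchanged on $\{r\le r_1\}$, and is at least $c\,g_{\R^3}$ with $c$ independent of $r_1$. A set of perimeter at most $A$ therefore has bounded Euclidean volume. It can be truncated at a radius in $(r_1/2,r_1)$ at a cost $O(1/r_1)$ in perimeter, so the perimeter bound persists up to a small error.

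Now choose a global asymptotically flat chart for the new slice, centred at a point where $\mu>|J|_g$. Let $0<s<2\kappa-1$ and $\Phi(r)=\int_r^\infty t^{-2}\exp(-\Lambda t^{-s})\,dt$. Since $|\Delta r-2|\nabla r|^2/r|+|k|_g\le Cr^{-1-s}$, for large $\Lambda$ we have
\[
-\Delta\Phi-|k|_g|\nabla\Phi|\ge r^{-1-s}|\Phi'|.
\]
For $\phi=1+t\Phi$, the quantity $\mu-|J|$ of $(\phi^4g,\phi^2k)$ is at least $\phi^{-4}(\mu-|J|_g)+4t\phi^{-5}r^{-1-s}|\Phi'|$. This gives \eqref{strict}, and we take $t>0$ small.
\end{proof}

\subsection*{Conventions}
Fix an $(\e,\eta)$-body with $\eta$ small. We pass to global $\gamma_0$-harmonic coordinates, still called $x$, which differ from the given ones by $O(\e)$ in the weighted norm of growth $1/4$. The bounds of Definition \ref{body} persist up to a constant factor, with $C^4$ in place of $C^5$. The matter lies in $\{|x|<\frac12\}$, and we keep the name $B$ for the slightly deformed ball. Constants $C,c>0$ depend only on $\rho$ and $\alpha$. Constants $C'$ may also depend on the competing data and on parameters already chosen.

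\section{The Jang equation with a stationary reference}\label{S3}

In Sections \ref{S3}--\ref{S5}, $(N,g,k)$ is asymptotically flat with $N\cong\R^3$, and $r$ is the radius in a global chart. Except in Section \ref{S4}, we assume \eqref{strict}. Given a function $V>0$ and a $1$-form $\vt$, set
\begin{gather*}
\omega=V\vt,\qquad \bg=g+\omega^2,\qquad \Gamma=\sqrt{1+|\omega|_g^2},\\
L=V\Gamma,\qquad Y=V\omega^{\sharp_g},\qquad v=Y/L.
\end{gather*}
Then $\bg^{-1}=g^{-1}-v\otimes v$, and the volume forms are related by $d\bar v=\Gamma\,dv$. Norms without a subscript refer to $\bg$. Thus $|\omega|<1$, and $|\cdot|\le|\cdot|_g\le\Gamma|\cdot|$ on forms.

The slice $\{t=0\}$ of $-V^2(dt+\vt)^2+\bg$ has metric $g$, lapse $L$, shift $-Y$ and second fundamental form $\bar k=L^{-1}\operatorname{Sym}\nabla Y$. Let $n$ be its unit normal, and put
\[
a=\bar k-k,\qquad \Pi=a-(\tr_ga)g,\qquad q=a(v,\cdot),\qquad \sigma=\tr_{\bg}a.
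\]
Splitting $\nabla Y$ into its symmetric and skew parts gives
\be\label{DY}
\nabla Y=L(k+a)+dV\wedge\omega+\tfrac12V^2d\vt.
\ee

\begin{lemma}
We have
\begin{align}
2\G(n,\p_t)\,dv&=V\big(R(\bg)+\tfrac12V^2|d\vt|^2\big)d\bar v+d(\vt\wedge T),\label{I1}\\
2\G(n,\p_t)&=2L(\mu-J(v))+L\langle\Pi,a\rangle_g-2\dv_g(\Pi Y)\label{I2}\\
&=L\big(2(\mu-J(v))+|a|^2+2|q|^2\big)-2\dv_g(L\bg^{-1}q)\notag\\
&\qquad+L\big(\sigma^2+2\sigma\tr_gk+2v(\sigma)\big),\label{I3}\\
q+k(v,\cdot)&=d\log\Gamma+\langle\omega,d\log V\rangle\omega+\tfrac12V\,d\vt(\bg^{-1}\omega,\cdot).\label{I4}
\end{align}
\end{lemma}

\begin{proof}
The normal is $\Gamma$ times the sum of $e_0$ and the horizontal lift of $\bg^{-1}\omega$, so \eqref{I1} follows from \eqref{KK}. If $\bar\mu,\bar J$ belong to $(g,\bar k)$, then $\G(n,\p_t)=L\bar\mu-\bar J(Y)$, while
\[
2(\bar\mu-\mu)=\langle\Pi,a\rangle_g-2\langle\Pi,\bar k\rangle_g,\qquad (\bar J-J)(Y)=\dv_g(\Pi Y)-L\langle\Pi,\bar k\rangle_g.
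\]
This is \eqref{I2}. For \eqref{I3} substitute $\Pi v=\bg^{-1}q-\sigma v$ and
\[
\langle\Pi,a\rangle_g=|a|^2+2|q|^2-\sigma^2-2\sigma q(v),\qquad \dv_gY=L(\tr_gk+\sigma+q(v)).
\]
Finally \eqref{I4} follows from $2L\bar k(Y,\cdot)=\iota_YdY^\flat+d|Y|_g^2$, with $Y^\flat=V^2\vt$ and $|Y|_g^2=V^2(\Gamma^2-1)$.
\end{proof}

For large $K$, let $\ell_K:\R\to[0,1]$ be smooth, equal to $1$ for $t\le K$ and to $0$ for $t\ge K^2$, with $|t\ell_K'(t)|\le2/\log K$. Given $K_1$, let $\cK$ be the convex set of pairs $z=(\phi,\theta)$ of a smooth function and a smooth $1$-form, supported in $\{r\le K_1^2+1\}$, with $|\phi|\le\e$ and $|\theta|_{g_{\R^3}}\le K_1^3$. To $z\in\cK$ and a function $f$ we associate
\be\label{ansatz}
V=1+\ell\phi,\qquad \vt=df+\ell\theta,\qquad \ell=\ell_{K_2}(\Gamma).
\ee
The last equation is implicit. When $K_1^3/\log K_2$ is small, its right side is a contraction in $\ell\in[0,1]$, so $\ell$ is a smooth function of the point and of $df$. Its purpose is to give a gradient bound independent of $z$.

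\begin{prop}\label{jang}
Given $\tau>0$ and $K_1$, the following holds for all large $K_2$. For each $z\in\cK$ the equation $\sigma=\tau f$ has a unique smooth solution $f$ that is $O(r^{-1-\kappa})$ together with three derivatives. It satisfies $\Gamma\le3K_2^2$, and depends continuously on $z$ in finite-dimensional subsets of $\cK$.
\end{prop}

\begin{proof}
The equation is $\bg^{ij}\nabla_i(V^2\vt_j)=L(\tr_{\bg}k+\tau f)$. Vary $df$ by a covector $p$. Since $|\delta\log\Gamma|\le|\delta\omega|$, we get $|\delta\ell|\le C|p|/\log K_2$, and hence
\[
|\delta(V^2\vt)-V^2p|\le C'K_1^3|p|/\log K_2.
\]
So the equation is quasilinear elliptic, and $f$ itself enters only through $\tau f$.

We use the continuity method of \cite{SY} with $(tk,tz)$, $0\le t\le1$, in the space of $C^{2,1/2}$ functions whose local norms tend to zero at infinity. The linearization is invertible because $\tau>0$, and the maximum principle bounds $f$. Where $|df|_g\ge2K_2^2$ we have $\ell=0$, and the equation is the regularized Jang equation of \cite{SY}. Differentiating it along $\nabla f$ at a maximum of $|df|_g$ in that region gives $\tau|df|_g\le C'$, with $C'$ depending only on $(g,k)$. Thus $|df|_g\le2K_2^2$ when $K_2$ is large.

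The H\"older gradient estimate \cite[Chapter 13]{GT} and Schauder estimates now apply. Outside a compact set, a multiple of $r^{-1-\kappa}$ is a barrier. Uniqueness follows from the comparison principle, and continuity from uniqueness and these estimates.
\end{proof}

The metric $\bg$ has the same energy $E$ as $g$. Let $u=(u^1,u^2,u^3)$ be given by Theorem \ref{HKK} with $H=\lambda\sigma^2$, normalized to vanish at the origin. The difference of two solutions grows sublinearly and solves a linear elliptic equation with $O(r^{-2})$ drift and no zeroth order term. The maximum principle and weighted elliptic estimates therefore show that $u$ is unique, and continuous in $C^2_{loc}$ as $z$ varies in a finite-dimensional set. Put
\be\label{PQ}
P=\frac13\sum_i|du^i|,\qquad \Q=\frac13\sum_i\frac{|\bar\nabla^2u^i|^2}{|du^i|},\qquad\text{so that}\qquad |dP|^2\le P\Q.
\ee
For a Lipschitz weight $w$ with $P/2\le w\le2P$ and $w-1=O_1(r^{-1/2-})$, define $\psi=w/V$ and
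\begin{gather*}
\cH=\int(\Q+PR(\bg))\,d\bar v-2\int\psi\,\G(n,\p_t)\,dv,\\
\cM=\int w(\mu-J(v))\,d\bar v,\qquad \cA=\int P(|a|^2+|q|^2)\,d\bar v.
\end{gather*}

\begin{prop}\label{basic}
Given $\delta>0$, there is $\lambda=\lambda(g,k,\delta)$ such that for $\tau\le1/(30\lambda^2)$,
\begin{align*}
16\pi E\ge\cH&+(2-\delta)\cM+\int\big(w|a|^2+2w|q|^2+2V\langle q,d\psi\rangle\big)d\bar v\\
&-\tau\int wV\Gamma\big(|\ell\theta|^2-|\vt|^2\big)d\bar v.
\end{align*}
\end{prop}

\begin{proof}
Average Theorem \ref{HKK} over $i$, and integrate \eqref{I3} against $\psi$. There is no flux at infinity since $q=O(r^{-2-2\kappa})$. It remains to estimate the terms containing $\sigma$. We have
\begin{gather*}
2v(\sigma)=2\tau V\Gamma\langle\vt,df\rangle=\tau V\Gamma(|\vt|^2+|df|^2-|\ell\theta|^2),\\
\tfrac43P|dH|\le w\big(\tfrac12\sigma^2+15\lambda^2\tau^2|df|^2\big).
\end{gather*}
The terms in $|df|^2$ have non-negative sum. What is left is at least $w(\frac12\sigma^2+\frac16\lambda^2\sigma^4+2\sigma\tr_gk)$. The bracket is at least $-2(\tr_gk)^2$, and its minimum over $\sigma\in\R$ tends to zero uniformly as $\lambda\to\infty$. By \eqref{strict} it is at least $-\delta(\mu-|J|_g)$ for large $\lambda$.
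\end{proof}

\section{Comparison with the reference spacetime}\label{S4}

Let $F:N\to\R^3$ be $u$ followed by any Euclidean isometry. This section uses no equation for $u$, $V$ or $\vt$. We use only their asymptotics and the bound $|V-1|\le C\e$.

Let $s$ be the norm of the matrix $(\langle dF^i,dF^j\rangle-\delta^{ij})$. On $\{s<\frac12\}$ we use $y=F$ as local coordinates, with Lebesgue measure $dy$ and $\y=(1+|y|^2)^{1/2}$. Reference quantities are pulled back by $F$, with Hodge stars taken in the orientation of $N$. Write
\[
h=\bg-\gamma_0,\qquad \dot V=V-V_0,\qquad \dot\vt=\vt-\vt_0.
\]
In these coordinates $P=P(\bg)$ is a function of the metric coefficients, and $\Q\,d\bar v=\mathcal Q(\bg,\p\bg)\,dy$. The quadratic form $\mathcal Q(\bg,\cdot)$ is uniformly positive definite, because the Christoffel symbols determine $\p\bg$. Let $P'$ be the derivative of $P$ at $\gamma_0$.

Fix a cutoff $\chi=\chi(s)$, equal to $1$ for $s\le\frac18$ and to $0$ for $s\ge\frac14$. Let $\cT=\{\frac18\le s\le\frac14\}$. From now on
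\[
w=P+\chi W,\qquad W=V_0-P(\gamma_0),
\]
so $w/P=1+O(\e)$. The distance from the reference is measured by
\begin{align*}
\cE&=\int\chi\,\mathcal Q(\bg,\p h)\,dy+\int(1-\chi)\Q\,d\bar v,\\
\cD&=\int\chi\big(|d\dot V|^2+|d\dot\vt|^2+\y^{-2}\dot V^2\big)dy+\int(1-\chi)P\big(|dV|^2+|d\vt|^2\big)d\bar v.
\end{align*}
Although $F$ need not be injective, Euclidean inequalities can be used after summing over its fibres.

\begin{lemma}\label{hardy}
We have
\begin{gather}
\int_{\{s\le1/4\}}\y^{-2}|h|^2dy+\int_\cT\big(|\p\bg|^2+\y^{-2}\big)dy\le C\cE,\label{H1}\\
\int_{\{s\le1/4\}}|h|^6dy\le C\cE^3,\qquad \int_\cT|\p\bg|\,dy\le C\cE^2.\label{H2}
\end{gather}
If $b$ is integrable on $\R^3$ and $|b|\le\y^{-2}$, then
\be\label{count}
\Big|\int_N\chi\,b(y)\,dy-\int_{\R^3}b\Big|\le C\cE.
\ee
\end{lemma}

\begin{proof}
Let $\varphi=\tilde\chi(s)|h|$, where the cutoff $\tilde\chi$ is $1$ for $s\le\frac14$ and $0$ for $s\ge\frac38$. Since $|h|\ge c$ for $\frac18\le s\le\frac38$,
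\[
\int|\p\varphi|^2dy\le C\cE+C\e^2\int\y^{-2}\varphi^2dy.
\]
The map $F$ is proper and is a local diffeomorphism near the support of $\varphi$. Hence $\bar\varphi(y)=(\sum_{F^{-1}(y)}\varphi^2)^{1/2}$ is Lipschitz, decays faster than $|y|^{-1/2}$, and satisfies $|\p\bar\varphi|^2\le\sum|\p\varphi|^2$. Hardy's inequality for $\bar\varphi$ absorbs the last term above and gives \eqref{H1}. Sobolev's inequality gives the first part of \eqref{H2}. So $\cT$ has volume at most $C\cE^3$, and the second part follows by Cauchy--Schwarz.

The function $\nu(y)=\sum_{F^{-1}(y)}\chi$ equals $1$ for large $|y|$. Since $\dv(y/\y^2)\ge\y^{-2}$,
\[
\int_{\R^3}\y^{-2}|\nu-1|\le\int_{\R^3}\y^{-1}|\p\nu|\le C\int_\cT\y^{-1}|\p\bg|\,dy\le C\cE.\qedhere
\]
\end{proof}

Let $\cM_0=\int\G_0(n_0,\p_t)\,dv_{g_0}=\e\int\rho+O(\eta\e)$ be the value of $\cM$ for the reference. Define the $3$-form
\[
\Theta=\big(V_0\langle\G_0,h\rangle_{\gamma_0}-2\G_0(e_0,e_0)P'(h)\big)dv_{\gamma_0}+\big((\psi-1)\vt-\dot\vt\big)\wedge dT_0.
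\]
By \eqref{KK}, it vanishes wherever $y$ lies in the vacuum region. Fix a smooth $b\ge0$, equal to $1$ on $\{|y|\le\frac12\}$ and supported in $\{|y|<\frac34\}$. On the support of $\chi$,
\be\label{Theta}
|\Theta|\le C\e\,b(y)\,(|h|+\eta).
\ee

\begin{prop}\label{expand}
We have
\begin{gather}
\Big(\int P^{-1}V^2|d\psi|^2d\bar v\Big)^{1/2}\le(1+C\e)\sqrt\cE+C\sqrt\cD,\label{dpsi}\\
\cH=16\pi m_0-2\cM_0+\cE+\int\chi\Theta+O\big(\e\cE+\sqrt{\cE\cD}+\cD\big).\label{Hexp}
\end{gather}
\end{prop}

\begin{proof}
Write $DP$ for the derivative of $P$ at $\bg$. Then
\[
dw-\chi\,dV_0=(1-\chi)dP+\chi\,DP(\p h)+W\,d\chi+O(\e\chi\y^{-1}|h|).
\]
The inequality in \eqref{PQ} is algebraic in the first derivatives of the metric, so it also holds with $\p h$ in place of $\p\bg$. By convexity and \eqref{H1}, $\int P^{-1}|dw-\chi\,dV_0|^2d\bar v\le(1+C\e)\cE$. Now \eqref{dpsi} follows from
\[
V\,d\psi=(dw-\chi\,dV_0)-\psi(dV-\chi\,dV_0)-\chi(\psi-1)dV_0,
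\]
since $\psi\le CP$, and $|\psi-1|\le C(|h|+|\dot V|)$ on the support of $\chi$.

By \eqref{I1}, $\cH=\cH_1+\cH_2$, where
\[
\cH_1=\int(\Q-\chi WR(\bg))\,d\bar v,\qquad \cH_2=-\frac12\int\psi\,d\vt\wedge T+\int d\psi\wedge\vt\wedge T.
\]
Here and below the boundary terms at infinity vanish, because all decay rates exceed $\frac12$. In each integration by parts below, the term containing $d\chi$ is bounded by $C\e\int_\cT|\p\bg|(|\p\bg|+\y^{-1})\,dy\le C\e\cE$.

\emph{The term $\cH_1$.} Write $R(\bg)\,d\bar v=(\p_cA_1^c+A_2)\,dy$, with $A_1$ linear and $A_2$ quadratic in $\p\bg$. Then
\[
\cH_1=\int(1-\chi)\Q\,d\bar v+\int\chi\cL\,dy+O(\e\cE),\qquad \cL=\mathcal Q+A_1^c\p_cW-WA_2.
\]
We have $|W|\le C\e$ and $|\p W|+|\p\gamma_0|\le C\e\y^{-1}$. Taylor expansion of $\cL(y,\bg,\p\bg)$ about $\gamma_0$ therefore gives
\[
\cL=\cL_0+\cL_0'(h,\p h)+\mathcal Q(\bg,\p h)+O\big(\e|\p h|^2+\e\y^{-2}|h|^2\big).
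\]
Apply \eqref{count} to $\cL_0$, and integrate the linear term by parts. To identify the results, apply Lemma \ref{exact} to a compactly supported perturbation $\gamma$ of $\gamma_0$:
\[
\int_{\R^3}\cL(\gamma)=16\pi m_0-\int(P(\gamma)+W)R(\gamma)\,dv_\gamma+\frac13\sum_i\int\frac{(\Delta_\gamma u^i)^2}{|du^i|_\gamma}dv_\gamma.
\]
Here the $u^i$ are affine functions of $y$, hence $\gamma_0$-harmonic, so the last sum vanishes to second order. The constant term of $\cH_1$ is thus $16\pi m_0-\int V_0R(\gamma_0)\,dv_{\gamma_0}$. Its linear term is the integral against $\chi$ of $-R(\gamma_0)P'(h)\,dv_{\gamma_0}$, minus the gradient of $\int V_0R(\gamma)\,dv_\gamma$ paired with $h$. The remaining terms are $\cE+O(\e\cE)$.

\emph{The term $\cH_2$.} Let $\varpi=d\vt_0\wedge T_0=V_0^3|d\vt_0|^2_{\gamma_0}dv_{\gamma_0}$, and let $\approx$ denote equality up to the error in \eqref{Hexp}. The part of the first integral weighted by $1-\chi$ is $O(\cD)$. Expanding the rest, and using \eqref{count} and one integration by parts,
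\begin{align*}
-\frac12\int\psi\,d\vt\wedge T\approx-\frac12\int_{\R^3}\varpi&-\frac12\int\chi\Big[\Big(\psi-1+\frac{3\dot V}{V_0}\Big)\varpi+\varpi'(h)\Big]\\
&-\int\chi\,\dot\vt\wedge dT_0,
\end{align*}
where $\varpi'$ is the derivative of $\varpi$ in the metric.

In the second integral we may replace $T$ by $\chi T_0$. This follows from \eqref{dpsi}, the bound $|\vt|\le C$, and $\int P|T-\chi T_0|^2d\bar v\le C(\cD+\e^2\cE)$. Integrating by parts and replacing $d\vt$ by $d\vt_0$,
\[
\int d\psi\wedge\vt\wedge T\approx-\int\chi(\psi-1)(\varpi-\vt\wedge dT_0).
\]

To first order, $\psi-1+\dot V/V_0=P'(h)/V_0$. The linear multiples of $\varpi$ therefore add up to $-\frac32P'(h)\varpi/V_0$. By \eqref{KK}, this combines with $-R(\gamma_0)P'(h)\,dv_{\gamma_0}$ to give the $P'(h)$ term of $\Theta$. The other terms in $h$ are minus the gradient of \eqref{action}, which is the first term of $\Theta$. The constants add up to $16\pi m_0-2\cM_0$ by \eqref{I1}.
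\end{proof}

\section{The choice of lapse and twist}\label{S5}

From now on $N$ contains a copy of $B$, with its coordinates $x$. We first choose the Euclidean isometry in the definition of $F$.

Let $\zeta_0=\zeta_0(s,\Gamma)$ be a cutoff supported in $\{s\le\frac18,\ \Gamma\le2\}$ and equal to $1$ on $\{s\le\frac1{16},\ \Gamma\le\frac32\}$. Let $\mathsf A$ be the mean of $\zeta_0\,\p u/\p x$ over $B$. If $\mathsf A$ is singular, put $F=u$. Otherwise let $O$ be the orthogonal factor in its polar decomposition, and put $F=O^{-1}u-y_0$. The vector $y_0$ is uniquely determined by the first of the conditions
\be\label{norm}
\int_B\arctan(F^i-x^i)\,dx=0,\qquad \int_B\zeta_0\frac{\p F}{\p x}\,dx\ \text{ is symmetric positive definite},
\ee
and the second holds by the choice of $O$. Let $\varkappa\in[0,1]$ be a continuous function of $\mathsf A$, equal to $1$ within distance $\frac14$ of $O(3)$ and to $0$ beyond distance $\frac12$.

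To each $z\in\cK$ we have now associated $f,\bg,u,F$. We would like $z$ to agree with
\[
\hat z=(\hat\phi,\hat\theta)=\hat\chi\,F^*(V_0-1,\vt_0),
\]
where
\[
\hat\chi=\varkappa\,\chi\,\ell_{K_0}(|y|)\,\ell_*,\qquad \ell_*=\ell_{K_1}(\Gamma)\,\ell_{K_1}(r).
\]
For large $K_1$, this $C^1$ pair satisfies the pointwise bounds defining $\cK$. It depends continuously on $z$ in finite-dimensional sets. Define
\begin{gather*}
\|z'\|_z^2=\int P\big(|dz'|^2+\Gamma|z'|^2\big)d\bar v,\qquad \cB=\int P\,|d\hat\chi\wedge F^*(V_0-1,\vt_0)|^2d\bar v,\\
\cO=\int\chi(1-\hat\chi)\y^{-7/2}dy,\qquad \cW=1+\cE+\cA+\cD+\cM.
\end{gather*}
By Lemma \ref{hardy}, \eqref{strict} and \eqref{I4},
\be\label{W}
\int\big(\Q+P|dV|^2+P|d\vt|^2+P|d\log\Gamma|^2\big)d\bar v\le C'\cW,
\ee
where $C'$ depends only on $(g,k)$.

\begin{lemma}\label{fixed}
With all other parameters fixed, there is $z\in\cK$ such that $\|z-\hat z\|_z^2\le5\cB+\delta\cW$.
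\end{lemma}

\begin{proof}
Let $\cK_j$ be the convex hull of $0$ and the first $j$ terms of a $C^1$-dense sequence in $\cK$. The function $\|z'-\hat z\|_z$ is continuous on $\cK_j\times\cK_j$ and convex in $z'$. Kakutani's theorem gives $z_j\in\cK_j$ with
\be\label{best}
\|z_j-\hat z_j\|_{z_j}\le\|z'-\hat z_j\|_{z_j}\qquad\text{for all }z'\in\cK_j.
\ee
Split $d\hat z_j=\mathsf m_j+\mathsf d_j$, where $\mathsf m_j=\hat\chi_jF_j^*(dV_0,d\vt_0)$. The remainder $\mathsf d_j$ is the form appearing in $\cB_j$. Since $\Gamma_j\le3K_2^2$, the metrics $\bg_j$ are uniformly equivalent to $g$. Taking $z'=0$ gives $\|z_j-\hat z_j\|_{z_j}^2\le2\cB_j+C'$. We are therefore done unless $\cW_j$ is bounded, which we now assume.

We work on $\{r\le K_1^2+2\}$. Write $\|z'\|_{z_j}=\|S_j(dz',z')\|_{L^2}$, where the matrix $S_j$ is $\sqrt{P_j}$ times a smooth function of the point and of $\omega_j$. By \eqref{strict}, $\int P_j\le C'\cM_j$. By \eqref{PQ}, \eqref{DY} and \eqref{W}, both $\nabla\sqrt{P_j}$ and $\sqrt{P_j}\,\nabla\omega_j$ are bounded in $L^2$. Hence $S_j$ is bounded in $H^1$. On the support of $\hat\chi_j$ we have $P_j\sim1$, and $F_j$ and $dF_j$ are bounded. The same estimates then bound $\hat z_j$ and $\mathsf m_j$ in $H^1\cap L^\infty$, and bound $\cB_j$.

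Pass to a subsequence along which $S_j\to S\in H^1$ in $L^2$, $(\hat z_j,\mathsf m_j)\to(z_\infty,\mathsf m)$ boundedly almost everywhere, $\mathsf d_j\rightharpoonup\mathsf d$ in $L^2$, and $\cB_j\to\cB_\infty$. Then $dz_\infty=\mathsf m+\mathsf d$, and $\|S(\mathsf d,0)\|^2_{L^2}\le\cB_\infty$ by lower semicontinuity. So for each fixed $z'\in\cK$,
\[
\limsup_j\|z'-\hat z_j\|_{z_j}\le\|S(dz'-dz_\infty,z'-z_\infty)\|_{L^2}+2\sqrt{\cB_\infty}.
\]
Take for $z'$ a mollification $\varrho_t*z_\infty$, which lies in $\cK$. The commutator lemma \cite[Lemma II.1]{DL} states that $S\,\p(\varrho_t*z_\infty)-\varrho_t*(S\,\p z_\infty)\to0$ in $L^2_{loc}$ when $S\in H^1$ and $z_\infty\in L^\infty$. As $S(dz_\infty,0)\in L^2$, the first term on the right tends to zero with $t$. Approximate $z'$ in $C^1$ by an element of $\bigcup\cK_j$ and use \eqref{best}.
\end{proof}

\begin{prop}\label{main}
Given $\delta>0$, we can choose $\lambda,K_0,\tau,K_1,K_2$, in this order, and $z\in\cK$ so that
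\begin{gather}
\cD\le C\e^2(\cE+\cO)+C\delta\cW,\label{M1}\\
\begin{split}
16\pi(E-m_0)\ge{}&\tfrac14(\cE+\cA)+2(\cM-\cM_0)+\int\chi\Theta\\
&-C\e^2(\cE+\cO)-C\delta\cW.
\end{split}\label{M2}
\end{gather}
Moreover $\cO\le C(1+\cE)$, and if $\varkappa=1$ then
\be\label{M3}
\cO\le C\int_{\{|y|\le1/2\}}\chi(1-\ell_*)\,dy+C\cE+C\delta\cW.
\ee
\end{prop}

\begin{proof}
Choose $\lambda$ by Proposition \ref{basic}. By \eqref{count}, $\cO\le C(1+\cE)$, and for large $K_0$,
\[
\int_{\{|y|\ge K_0\}}\chi\y^{-7/2}dy\le\delta\cW.
\]
Also $\int_{\{|y|\le K_0^2\}}\chi\,dy\le C'\cW$. Take $\tau\le\min(1,1/(30\lambda^2),\delta/C')$. We have $|d\ell_*|\le C|d\log\Gamma|/\log K_1+C'/K_1$. So by \eqref{W}, for large $K_1$,
\[
\int_{\{|y|\le K_0^2\}}\chi\big(|d\ell_*|+|d\ell_*|^2\big)dy\le\delta\cW.
\]
These bounds and \eqref{H1} give $\cB\le C\e^2\cE+C\delta\cW$. Finally take $K_2\ge K_1^2$ so large that Proposition \ref{jang} applies and, by \eqref{W}, $\int P|z|^2|d\ell|^2d\bar v\le\delta\cW$ for all $z\in\cK$. Lemma \ref{fixed} gives $z$ with
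\[
\|z-\hat z\|_z^2\le C\e^2\cE+C\delta\cW.
\]
Since $\ell=1$ on the support of $\hat z$, we have $\ell z=\hat z+\ell(z-\hat z)$ and
\[
(dV,d\vt)=d\hat z+\ell\,d(z-\hat z)+d\ell\wedge z.
\]
Together with \eqref{H1}, this proves \eqref{M1}.

Now insert \eqref{Hexp} in Proposition \ref{basic}, and use \eqref{dpsi} with
\[
2V|q||d\psi|\le\tfrac32w|q|^2+\tfrac23w^{-1}V^2|d\psi|^2.
\]
This leaves $\frac14(\cE+\cA)-C\cD$. For the term with the factor $\tau$, note that $|\ell\theta|^2\le2|\hat\theta|^2+2|\theta-\hat\theta|^2$. Also $\Gamma(2|\hat\theta|^2-|\vt|^2)\le4|\hat\theta|^2$, because $|\hat\theta|\le C\e$ and $V^2|\vt|^2=1-\Gamma^{-2}$. That term therefore costs at most $C\|z-\hat z\|_z^2+C\delta\cW$, and \eqref{M2} follows.

For \eqref{M3}, let $\nu(y)=\sum_{F^{-1}(y)}\chi(1-\ell_*)$. Integration along rays gives
\[
\int_{|y|\le K_0}\y^{-7/2}\nu\le C\int_{|y|\le1/2}\nu+C\int_{|y|\le K_0}\y^{-1}|\p\nu|,
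\]
and the last integral is at most $C\cE+C\delta\cW$.
\end{proof}

\section{Minimality of stationary extensions}\label{S6}

Glue an $\alpha$-admissible extension to $B$ to obtain $N\cong\R^3$. Suppose that $E_*\le m_0$ for some $\mathbf v$, where $E_*$ is as in Lemma \ref{reduce}. Given $0<\delta\le\eta\e$, that lemma provides data $(g,k)$ satisfying \eqref{strict} and
\[
E\le E_*+\delta,\qquad \|g-g_0\|_{W^{2,4}(B)}+\|k-k_0\|_{W^{1,4}(B)}\le\delta,
\]
in which every bounded set containing $B$ has perimeter at least $\alpha$. We apply Proposition \ref{main} to this data. Below, $o(1)$ denotes a quantity that tends to zero with $\eta$, uniformly in all other choices.

It remains to show that $F$ puts the body in the right place. On $B$ write
\[
\xi=F-x,\quad \beta=\vt-\vt_0(x),\quad X'=(\p\xi,V-V_0(x),\beta),\quad X=(\xi,X'),
\]
where the argument $x$ indicates that no pull-back is taken. These quantities are measured in Euclidean norms. Set
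\[
\cN=\cE+\cA+\cD+\int_B\rho\min(|\beta|^2,1)\,dx+\delta.
\]

\begin{lemma}\label{small}
We have $\cW\le C$, $\cN=o(1)$, and $\int_B\min(s,1)\,dx=o(1)$.
\end{lemma}

\begin{proof}
By \eqref{Theta} and Lemma \ref{hardy}, $|\int\chi\Theta|\le\frac18\cE+C\eta\e$. So \eqref{M1} and \eqref{M2} give
\[
\cW\le C,\qquad \cE+\cA+\cD\le C\e,\qquad \cM\le\cM_0+C\eta\e.
\]
By \eqref{H2} and the coarea formula, some bounded set $U=\{s>t\}$ with $\frac18<t<\frac14$ has $\bg$-perimeter at most $C\e^2$. Its $g$-perimeter is no larger. By the relative isoperimetric inequality, either $|B\cap U|$ or $|B\setminus U|$ is at most $C\e^3$. In the second case the trace inequality for $BV(B)$ shows that $U\cup B$ has perimeter at most $C\e^2$, contradicting admissibility. Hence $|B\cap U|\le C\e^3$.

Since $dx\le C\,dy$ on $B\setminus U$, \eqref{H2} shows that $s\to0$ and $w\to1$ in measure on $B$ as $\eta\to0$. The integrand of $\cM$ is non-negative, so
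\[
\e\int_B\rho\min(w\Gamma,2)\,dx-C\eta\e\le\cM\le\e\int_B\rho\,dx+C\eta\e.
\]
Thus $\int_B\rho\min(\Gamma-1,1)\,dx=o(1)$, which controls the term in $\beta$.
\end{proof}

Fix $c_0>0$ so small that $\chi=\zeta_0=1$ wherever $|X|\le2c_0$.

\begin{lemma}\label{locate}
We have $\varkappa=1$ and $\|\min(|X|,2c_0)\|^2_{H^1(B)}\le C\cN$.
\end{lemma}

\begin{proof}
On $B\cap\{s\le\frac18,\ \Gamma\le2\}$ all our norms and measures are comparable, and
\be\label{DX}
|\p X'|\le C\big(|\p h|+|a|+|d\dot V|+|d\dot\vt|+\e\min(|X|,1)+\delta\big).
\ee
For $V$ this is immediate. For $\beta$, subtract from \eqref{DY} the same equation for the reference, in which $a=0$. For $\p\xi$, use
\be\label{Chr}
\p_i\p_jF^l=\bar\Gamma^c_{ij}[x]\,\p_cF^l-\bar\Gamma^l_{cd}[y]\,\p_iF^c\p_jF^d,
\ee
where $\bar\Gamma[x]$ and $\bar\Gamma[y]$ are the Christoffel symbols of $\bg$ in the two charts. Compare them with those of $\gamma_0$ at $x$ and at $y$, using the bounds on $\p V,\p\beta$ and on $\p h$ respectively.

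Let $Z=(\zeta_0X',1-\zeta_0)$, with mean $\bar Z$, and let $I=\int_B\min(|X|^2,1)\,dx$. Since $|X'|\ge c$ where $d\zeta_0\ne0$, \eqref{DX} and Poincar\'e's inequality give
\be\label{Z}
\|Z-\bar Z\|_{H^1}^2\le C\cN+C\e^2I=o(1).
\ee
Fix a ball $B'$ on which $\rho\ge c$. By Lemma \ref{small}, on $B'$ the quantities $1-\zeta_0$, $\beta$ and $\operatorname{dist}(\p F,O(3))$ tend to zero in measure. So $\mathsf A$ is within $o(1)$ of $O(3)$, and $\varkappa=1$. The second condition in \eqref{norm} then forces $\bar Z=o(1)$.

By the first condition in \eqref{norm}, the mean of $\zeta_0\arctan\xi^i$ is at most $C\|Z\|_{L^2}$ in absolute value. Its gradient is bounded by $C(|Z|+|\p Z|)$. Therefore
\be\label{I}
I\le C\|Z\|_{H^1}^2=o(1).
\ee
For a small fixed $c_1$, the set $B''=B'\cap\{|X|\le c_1\}$ thus has measure at least $|B'|/2$. On it $Z=(X',0)$, and linearizing the definitions of $h$ and $\dot V$ gives
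\[
|\operatorname{Sym}\p\xi|+|V-V_0(x)|\le C\big(|h|+|\dot V|+(c_1+\e)|X|+\delta\big).
\]
The $\p\xi$ component of $\bar Z$ is symmetric by \eqref{norm}, and $\int_{B''}|\beta|^2\le C\cN$. Averaging over $B''$ and using \eqref{H1} and \eqref{Z}, we find
\[
\|Z\|^2_{H^1}\le C\cN+C(c_1+\e)^2I.
\]
The last term is absorbed using \eqref{I}. The lemma follows, since $\p X=(\p\xi,\p X')$.
\end{proof}

Let $\zeta=\zeta(|X|)$ be a cutoff equal to $1$ for $|X|\le c_0$ and to $0$ for $|X|\ge2c_0$. We set $\zeta=0$ outside $B$. By Lemma \ref{locate} and Sobolev's inequality,
\be\label{zeta}
\int_B\zeta|X|^2\le C\cN,\qquad \int_B(1-\zeta)\le C\cN^3,\qquad \int_B|\p\zeta|\le C\cN^2.
\ee

\begin{lemma}\label{matter}
We have $\int(\chi-\zeta)\,b(y)\,dy\le C\cN$, and
\begin{align*}
2(\cM-\cM_0)+\int\chi\Theta\ge{}&c\e\int_B\rho\min(|\beta|^2,1)\,dx\\
&-C\e\sqrt{\cE\cN}-o(1)\e\cN-C\delta.
\end{align*}
\end{lemma}

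\begin{proof}
On the support of $\zeta$, $b(F)\det\p F=b+\dv(b\xi)+O(|X|^2)$. So \eqref{zeta} gives $\int\zeta\,b(y)\,dy\ge\int_{\R^3}b-C\cN$, and the first claim follows from \eqref{count}. With \eqref{Theta} and \eqref{H1} it yields
\[
\int(\chi-\zeta)|\Theta|\le C\e\big(\sqrt{\cE\cN}+\eta\cN\big).
\]
For the data $(g_0,k_0)$ and $|X|\le2c_0$, the density $2w(\mu-J(v))\,d\bar v+\Theta$ has the form $\Psi(x,X)\,dx$, with $\int\Psi(x,0)\,dx=2\cM_0$. Using $(g,k)$ instead changes its integral by $O(\delta)$. As the integrand of $\cM$ is non-negative, it suffices to bound $\int_B\zeta\Psi(x,X)\,dx$ from below.

The first variation vanishes:
\be\label{first}
\int_BD_X\Psi(x,0)\cdot(\tilde\xi,\p\tilde\xi,\tilde V,\tilde\beta)\,dx=0\qquad\text{for all }\tilde\xi,\tilde V,\tilde\beta.
\ee
To see this, take these fields smooth and compactly supported in $\R^3$. Apply \eqref{Hexp} to $(\R^3,g_0,k_0)$ with $F=x+t\tilde\xi$, $V=V_0+t\tilde V$ and $\vt=\vt_0+t\tilde\beta$. Then $\cE,\cD=O(t^2)$, while $a$, $\psi-1$ and $\bar\Delta F$ are $O(t)$ with compact support. Lemma \ref{exact} and \eqref{I2} give $\cH=16\pi m_0-2\cM+O(t^2)$. Hence $2(\cM-\cM_0)+\int\Theta=O(t^2)$, which is \eqref{first}.

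By Definition \ref{body} and \eqref{KK}, $\Psi=\e\Psi_1+O(\eta\e)$ with two derivatives in $X$, where
\[
\Psi_1=2\rho(x)P(g_{\R^3}+h_1)\Gamma_1-2\rho(x+\xi)P_1'(h_1)\det\p F.
\]
Here $h_1,\Gamma_1,P_1'$ are $h,\Gamma,P'$ computed with Minkowski space as the reference. The terms linear in $h_1$ cancel at $X=0$, so $\Psi_1=2\rho\Gamma_1+O(|h_1||X|)$. Moreover $\Gamma_1-1$ is comparable to $|\beta|^2$, and $|h_1|\le C(|h|+\e|X|+\delta)$. Therefore
\[
\Psi(x,X)\ge\Psi(x,0)+D_X\Psi(x,0)\cdot X+c\e\rho|\beta|^2-C\e|h||X|-C\eta\e|X|^2-C\delta.
\]
Multiply by $\zeta$ and integrate. By \eqref{first} for $\zeta\xi$, $\zeta(V-V_0(x))$ and $\zeta\beta$, the linear term is $O(\e\int_B|\p\zeta|)$. The lemma now follows from \eqref{zeta}, \eqref{H1} and $\cN=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We have $\ell_*=1$ on the support of $\zeta$. So \eqref{M3} and Lemma \ref{matter} give $\cO\le C\cN$, and then \eqref{M1} gives $\cD\le C\e^2\cN+C\delta$. Insert Lemma \ref{matter} in \eqref{M2}, and use $C\e\sqrt{\cE\cN}\le\frac18\cE+C\e^2\cN$. For small $\eta$ we obtain
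\be\label{final}
16\pi(E_*-m_0)\ge c\e\cN-C\delta.
\ee
Letting $\delta\to0$ shows that $E_*\le m_0$ implies $E_*=m_0$. Thus the original extension has $E_*\ge m_0$ for every $\mathbf v$. Since $16\pi m_0=2\e\int\rho+O(\eta\e)>0$, this means $E\ge\sqrt{m_0^2+|\mathbf P|^2}$.

Suppose equality holds, and choose $\mathbf v$ with $E_*=m_0$. Along a sequence $\delta_j\to0$ the approximating data converge locally in $C^1\times C^0$ to the original data, which we again call $(g,k)$. By \eqref{final}, $\cN_j\to0$. Hence $X_j\to0$ in measure on $B$. Also $\int|d\chi_j|_g\,dv\le\int|d\chi_j|\,d\bar v\to0$ by \eqref{H2}, so $\chi_j\to1$ in $W^{1,1}_{loc}(N)$.

Consider $\mathsf X_j=(F_j,dF_j,V_j,Y_j)$. On the support of $\chi_j$, equations \eqref{DY}, \eqref{Chr} and $dV=dV_0+d\dot V$ form a first order system
\[
\nabla\mathsf X_j=\Xi(\cdot,\mathsf X_j)+\mathsf e_j.
\]
Here $\Xi$ is smooth, and is obtained by setting $a,\p h,d\dot V,d\dot\vt$ to zero. The errors $\chi_j\mathsf e_j$ tend to zero in $L^2_{loc}$ on the sets where $\Gamma_j$ is below any fixed bound. Up to these errors, \eqref{DY} gives $|\nabla Y_j|_g\le C(1+|k|_g)(1+|Y_j|_g)$.

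It follows that for each $K$, a subsequence of $\chi_j\min(\log(1+|Y_j|_g),K)$ converges in $L^1_{loc}$ to a locally Lipschitz function. Its Lipschitz constants, and a bound for it on $B$, are independent of $K$. So on each compact set $Y_j$ is bounded off a set of vanishing measure. Since $|dF_j|_g\le C\Gamma_j$, the same argument applies to $F_j$.

Now apply $BV$ compactness to $\chi_j\Phi(\mathsf X_j)$ for compactly supported smooth $\Phi$. A subsequence of $\mathsf X_j$ converges almost everywhere to a locally bounded weak solution of $\nabla\mathsf X=\Xi(\cdot,\mathsf X)$, which is therefore smooth. The limit satisfies
\[
\bg=F^*\gamma_0,\qquad V=F^*V_0,\qquad d\vt=F^*d\vt_0,\qquad \bar k=k,
\]
and $X=0$ on $B$. As $\bg\ge g$ is complete, $F$ is a covering of $\R^3$, hence a diffeomorphism. Write $\vt-F^*\vt_0=dt$ with $t=0$ on $B$. Then $(t,F)$ embeds $(N,g,k)$ as a graph in the reference spacetime, and is the identity on $B$.
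\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Rescale so that $r=1$ and put $\bar m=m/r$. We replace the interior by a body. For a function $U$, write $\mathbf n[U]=((1+2\bar mU)g_{\R^3},1-\bar mU,0)$. By \eqref{asym},
\[
(\gamma_0,V_0,\vt_0)=\mathbf n[1/|x|]+\mathbf r,\qquad \mathbf r=\bar m^2\,O_5(|x|^{-2}).
\]
Let $\rho_1$ be a smooth, radial, non-increasing probability density that is positive exactly on $B_{1/4}$, and let $U=\rho_1*|x|^{-1}$. Let $\chi_1$ be a cutoff vanishing on $B_{1/16}$ and equal to $1$ outside $B_{1/8}$. The triple $\mathbf n[U]+\chi_1\mathbf r$ defines a stationary metric on $\R\times\R^3$ that equals the given one outside $B_{1/4}$. Its Einstein tensor is $8\pi\bar m\rho_1dt^2+O(\bar m^2)$ in $C^2$.

The error is in fact $O(\bar m^2\rho_1)$ pointwise. This is clear on $B_{1/8}$. Outside $B_{1/8}$ we have changed a vacuum triple by a constant multiple of $\bar m\varsigma$, where $\varsigma=1/|x|-U$. The error there is therefore $O(\bar m^2(|\varsigma|+|\varsigma'|+|\varsigma''|))$. Integrating $(|x|\varsigma)''=4\pi|x|\rho_1$ inward from $|x|=\frac14$, and using the monotonicity of $\rho_1$, bounds each of these three terms by $C\rho_1$.

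So for large $r$ the dominant energy condition holds on $\{t=0\}$. We have an $(\e,\eta)$-body with $\rho$ a fixed multiple of $\rho_1$, with $\e$ and $\eta$ fixed multiples of $\bar m$, and with $m_0=\bar m$. Extensions of $\Omega_r$ rescale to extensions of this body, so Theorem \ref{B} gives the inequality and its case of equality.

Finally, the stationary exterior is foliated by mean convex spheres, and so is $1$-admissible. It has $E=m$ and $\mathbf P=0$. Hence $\mathfrak m_B(\Omega_r)=m$.
\end{proof}

\end{document}
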